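\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\title{Stable rationality of Pfaffian complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

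\begin{abstract}
We prove that a very general complex Pfaffian hypersurface of degree $d\geq 5$ is stably rational if and only if its dimension is at least $2d-2$. Thus the classical construction that makes Pfaffian cubic fourfolds rational is optimal in each of these degrees. More generally, we determine which very general complete intersections of Pfaffian hypersurfaces with an equation of degree at least $4$ are stably rational, with the single exception of quartic fivefolds. The obstruction is read off from the initial forms of one Laurent polynomial, and it also yields examples defined over $\Q$.
\end{abstract}

\maketitle

\section{Introduction}

The rationality problem for hypersurfaces has been transformed by degeneration methods. Following the work of Voisin \cite{Voisin} and Colliot-Th\'el\`ene--Pirutka \cite{CTP}, the range in which very general hypersurfaces are known to be stably irrational grew in several steps \cite{Totaro, Schreieder, NicaiseOttem, LangeSchreieder}. It now includes all degrees $d\geq 4$ in all dimensions, by theorems of Hotchkiss \cite{Hotchkiss} and B\"ohning, von Bothmer, Pirutka, and Zhang \cite{BBPZ}. These results do not apply to special families, which is where the known constructions of rational hypersurfaces take place. The purpose of this paper is to locate the exact boundary between rational and stably irrational members in one of the oldest such families, the Pfaffians.

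A \emph{Pfaffian hypersurface} of degree $d$ in $\P^N=\P^N_{\C}$ is the zero locus of $\Pf(A)$, where $A$ is a skew-symmetric $(2d\times 2d)$--matrix of linear forms; see \cite{Beauville} for background. At a general point of the hypersurface the kernel of $A$ is a line in $\P^{2d-1}$, and intersecting this line with a fixed hyperplane gives a rational map to $\P^{2d-2}$ with linear fibers. This is how one sees that Pfaffian cubic fourfolds are rational \cite{BeauvilleDonagi}. Bolognesi, Ciliberto, and Verra prove that the general Pfaffian hypersurface of degree $d$ is rational whenever its dimension is at least $2d-2$ \cite[\S 8.2]{BCV}. It is Fano as soon as its dimension is at least $d-1$, so a gap of $d-1$ dimensions remains. We show that this gap consists of stably irrational varieties.

\begin{theorem}
\label{thm:hypersurface}
A very general Pfaffian hypersurface of degree $d\geq 5$ and positive dimension is stably rational if and only if its dimension is at least $2d-2$.
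\end{theorem}

The same dichotomy holds in higher codimension. Fix integers $d_1\geq \cdots \geq d_c\geq 2$ and set
\begin{equation*}
\delta = (d_1-1)+\cdots+(d_c-1).
\end{equation*}
Given a tuple $\vec{A}=(A_1,\ldots,A_c)$, where $A_i$ is a skew-symmetric $(2d_i\times 2d_i)$--matrix of linear forms on $\P^{D+c}$, let
\begin{equation*}
X(\vec{A}) = \{\Pf(A_1)=\cdots=\Pf(A_c)=0\}\subset \P^{D+c}.
\end{equation*}
For general $\vec{A}$ and $D\geq 1$, this is an integral variety of dimension $D$, singular when $D$ is large. Its anticanonical class is ample exactly when $D\geq \delta$.

\begin{theorem}
\label{thm:main}
Suppose that $d_1\geq 4$ and $D\geq 2$, and let $\vec{A}$ be very general.
\begin{enumerate}
\item If $D\geq 2\delta$, then $X(\vec{A})$ is rational.
\item If $D<2\delta$ and $(c,d_1,D)\neq (1,4,5)$, then a resolution of $X(\vec{A})$ is not universally $\CH_0$-trivial. In particular, $X(\vec{A})$ is neither stably rational nor retract rational. Moreover, it has no unirational parameterization of odd degree.
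\end{enumerate}
\end{theorem}

Part (1) is a direct extension of the classical construction, and the content of the theorem lies in part (2). Our argument does not reach the excluded case of Pfaffian quartic fivefolds; see Remark \ref{rmk:fivefold}. In the Fano range, the earlier results of this kind that we know in the literature concern families in which the general hypersurface happens to be Pfaffian. This is so for quartic threefolds \cite{IlievMarkushevich}, where stable irrationality is proved in \cite{CTP}. It is also so for cubic threefolds \cite{Beauville}, which lie outside the scope of Theorem \ref{thm:main} and are treated by Engel, de Gaay Fortman, and Schreieder \cite{EGFS}.

Our obstruction persists under small $p$-adic perturbations of the matrices. We therefore obtain examples with rational coefficients.

\begin{theorem}
\label{thm:arithmetic}
In every case covered by Theorem \ref{thm:main}(2), the tuples $\vec{A}$ defined over $\Q$ for which the complex variety $X(\vec{A})$ is integral and not stably rational are Zariski dense among all tuples.
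\end{theorem}

The proof has a tropical flavor. We study the points of $X(\vec{A})$ over valued fields at which certain coordinates $x_1,\ldots,x_n$ have valuations that are independent modulo $2$. For a suitable $\vec{A}$, only one initial form of the equation can vanish at such a point of a large box, and this confines the point to a smaller box. The gap between the two boxes obstructs rational equivalence, much as a disconnected real locus does.

Several ingredients come from earlier work. The use of the symbol $\{x_1,\ldots,x_n\}$ together with a quadratic form whose coefficients are monomials is due to Schreieder \cite{Schreieder}, and the practice of working with zero-cycles on an open subset is taken from Lange and Schreieder \cite{LangeSchreieder}. The comparison of valuations modulo $2$ is the argument behind Springer's theorem on quadratic forms. Detecting symbols by exterior powers of value groups is classical, and underlies Mikami's tropical $K$-groups \cite{Mikami}. What we add is a criterion that involves only a bounded region, so that small terms may be ignored, and a Pfaffian identity that uses this freedom to place two variables in each pair of rows. The latter is what makes the bound sharp.

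The paper is organized as follows. In \S\ref{sec:valuations} we prove the criterion. In \S\ref{sec:pfaffians} we treat the rational range and construct the model matrices. The criterion is verified near these matrices in \S\ref{sec:initial}, where we also deduce the three theorems above.

\section{Valuations and zero-cycles}
\label{sec:valuations}

We begin with some facts about symbols over valued fields, and then use them to bound Chow groups of zero-cycles from below. We refer to \cite{EnglerPrestel} for valuation theory and to \cite[Chapter 7]{GilleSzamuely} for Milnor $K$-theory.

\subsection{Valued fields and symbols}
\label{sec:symbols}

Throughout, fix an odd prime $p$ and a valuation $v$ on $\C$ that extends the $p$-adic valuation of $\Q$, with $v(p)=1$. A \emph{valued extension} is a field $F\supset \C$ with a valuation of arbitrary rank extending $v$. We denote this valuation by $v$ as well, and its value group by $\Gamma_F$. Elements of $2\Gamma_F$ are called \emph{even}. Every nonzero complex number has even valuation. We use three constructions.

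\begin{enumerate}
\item The field $F(\pi_1,\ldots,\pi_m)$ of rational functions carries the valuation
\begin{equation*}
v\Big(\sum_{\mu} a_{\mu}\pi^{\mu}\Big)=\min_{a_\mu\neq 0}\,(v(a_{\mu}),\mu)\in \Gamma_F\times \Z^m,
\end{equation*}
where the order is lexicographic. Here $0<v(\pi_i)<\gamma$ for every positive $\gamma\in\Gamma_F$. We say that the $\pi_i$ are adjoined \emph{with infinitesimal valuations}.

\item The strict henselization $L$ of $F$ has the same value group as $F$. Every finite extension $E$ of $L$ is henselian with separably closed residue field of odd characteristic. Hence each element of $E$ of valuation $0$ is a square.

\item For $E$ as in (2), the field $E((s))$ carries the valuation that sends a series with lowest term $as^j$ to $(j,v(a))\in \Z\times \Gamma_E$, ordered lexicographically. Again, each element of valuation $0$ is a square. If $v(f)\geq \gamma$ for some $\gamma\in \Gamma_E$, then $f\in E[[s]]$; if $v(f)\in \Gamma_E$, then $f$ is a unit of $E[[s]]$.
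\end{enumerate}

Write $k_r(F)=K_r^M(F)/2$ for Milnor $K$-theory modulo $2$.

\begin{lemma}
\label{lem:symbols}
Let $F$ be a valued extension and $a_1,\ldots,a_r\in F^{\times}$. If $v(a_1),\ldots,v(a_r)$ are linearly independent in $\Gamma_F/2\Gamma_F$, then $\{a_1,\ldots,a_r\}\neq 0$ in $k_r(F)$. The converse holds if every element of $F$ of valuation $0$ is a square.
\end{lemma}

\begin{proof}
For $a\neq 0,1$, we have $v(a)=0$, or $v(1-a)=0$, or $v(a)=v(1-a)$. Therefore
\begin{equation*}
\{a_1,\ldots,a_r\}\mapsto v(a_1)\wedge\cdots\wedge v(a_r)
\end{equation*}
respects the Steinberg relation and defines a homomorphism $k_r(F)\to \bigwedge^r(\Gamma_F/2\Gamma_F)$. This proves the first statement. Under the additional hypothesis, $F^{\times}/F^{\times 2}=\Gamma_F/2\Gamma_F$. As $-1$ is a square, we have $\{a,a\}=\{a,-1\}=0$ in $k_2(F)$. So the symbol is an alternating multilinear function on this vector space, and it vanishes on dependent tuples.
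\end{proof}

We also need Weil's reciprocity law in Milnor $K$-theory \cite[Proposition 7.4.4]{GilleSzamuely}. If $\overline{C}$ is a smooth projective integral curve over a field $L$ and $\xi\in k_{r+1}(L(\overline{C}))$, then
\begin{equation}
\label{eq:reciprocity}
\sum_{q} N_{L(q)/L}(\partial_q\xi)=0 \quad\text{in } k_r(L).
\end{equation}
The sum runs over the closed points $q$ of $\overline{C}$, and $\partial_q$ is the tame symbol.

\subsection{A boundedness criterion}

Recall that a smooth projective complex variety $Y$ is \emph{universally $\CH_0$-trivial} if the degree map $\CH_0(Y_L)\to\Z$ is an isomorphism for every field $L\supset\C$. Its kernel $A_0(Y_L)$ is a birational invariant of $Y$. Stably rational varieties are retract rational, and smooth projective retract rational varieties are universally $\CH_0$-trivial \cite[Lemme 1.5]{CTP}. If $Y$ has a unirational parameterization of degree $e$, then $e$ annihilates $A_0(Y_L)$ for every $L$; see \cite{ChatzistamatiouLevine}.

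Let $X$ be an integral projective complex variety and $U\subset X$ a nonempty affine open subset. Fix a closed embedding $(t_1,\ldots,t_m):U\hookrightarrow \A^m$ and units $x_1,\ldots,x_n$ on $U$, with $n\geq 1$. Let $F$ be a valued extension and $R$ an integer. A point $P\in U(F)$ is
\begin{itemize}
\item[-] \emph{independent} if $v(x_1(P)),\ldots,v(x_n(P))$ are linearly independent in $\Gamma_F/2\Gamma_F$;
\item[-] \emph{$R$-bounded} if $v(t_i(P))\geq -R$ for $i=1,\ldots,m$.
\end{itemize}

\begin{theorem}
\label{thm:criterion}
Suppose there is an integer $R$ with the following properties.
\begin{enumerate}
\item[(a)] Over every valued extension, each independent $(R+1)$-bounded point of $U$ is $R$-bounded.
\item[(b)] Over some valued extension, the smooth locus of $U$ has an independent $R$-bounded point.
\end{enumerate}
Let $\widetilde{X}$ be a projective resolution of $X$. Then there are a field $L\supset\C$ and a class in $A_0(\widetilde{X}_L)$ that is not annihilated by any odd integer.
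\end{theorem}

\begin{proof}
Let $P\in U(F)$ be a point as in (b). Adjoin $\pi_1,\ldots,\pi_m$ to $F$ with infinitesimal valuations, and let $L$ be the strict henselization of the resulting field. Set
\begin{equation*}
\varphi_i=\pi_i+(p^{R+1}t_i)^2 \qquad (i=1,\ldots,m),
\end{equation*}
and let $V\subset U_L$ be the open subset where all $\varphi_i$ are invertible. Its coordinate ring is generated over $L$ by the $t_i$ and the $\varphi_i^{-1}$. For a point $Q$ of $V$ with values in a field $F'\supset L$, define
\begin{equation*}
\beta(Q)=\{x_1(Q),\ldots,x_n(Q),\varphi_1(Q),\ldots,\varphi_m(Q)\}\in k_{n+m}(F').
\end{equation*}

\smallskip
\noindent\emph{Step 1: the support of $\beta$.} Suppose that $F'$ has a valuation extending that of $L$, in which all elements of valuation $0$ are squares. We claim that
\begin{equation}
\label{eq:support}
\beta(Q)\neq 0 \quad\Longrightarrow\quad v(t_i(Q))\geq -R \ \text{ and } \ v(\varphi_i(Q))=v(\pi_i) \ \text{ for all } i.
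\end{equation}
Indeed, if $\beta(Q)\neq0$, then Lemma \ref{lem:symbols} shows that $Q$ is independent and that no $v(\varphi_i(Q))$ is even. If $v(t_i(Q))<-R-1$, then the second summand of $\varphi_i(Q)$ has negative valuation, so $v(\varphi_i(Q))$ is even. Thus $Q$ is $(R+1)$-bounded, and it is $R$-bounded by (a). The second summand of $\varphi_i(Q)$ then has valuation at least $2$, which exceeds $v(\pi_i)$. This proves \eqref{eq:support}.

\smallskip
\noindent\emph{Step 2: a homomorphism on $\CH_0(V)$.} Define a homomorphism $\theta$ from zero-cycles on $V$ to $k_{n+m}(L)$ by sending a closed point $Q$ to $N_{L(Q)/L}\,\beta(Q)$. We show that $\theta(\dv g)=0$ for each closed integral curve $C\subset V$ and each $g\in L(C)^{\times}$.

Let $C'$ be the normalization of $C$, let $\overline{C}\supset C'$ be the smooth projective model, and let $\beta_C\in k_{n+m}(L(C))$ be the value of $\beta$ at the generic point of $C$. We apply \eqref{eq:reciprocity} to $\xi=\{g\}\cdot\beta_C$. At a closed point $q\in C'$, the entries of $\beta_C$ are units, so $\partial_q\xi=\ord_q(g)\,\beta(q)$. If $q$ lies over $Q\in C$, then
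\begin{equation*}
N_{L(q)/L}\,\beta(q)=[L(q):L(Q)]\;N_{L(Q)/L}\,\beta(Q).
\end{equation*}
Hence the points of $C'$ contribute exactly $\theta(\dv g)$ to the sum in \eqref{eq:reciprocity}.

Now let $q\in \overline{C}\setminus C'$ and $E=L(q)$. The completion of $L(C)$ at $q$ is isomorphic over $L$ to $E((s))$, to which we give the valuation from \S\ref{sec:symbols}(3). The generic point of $C$ defines a point $Q\in V(E((s)))$. If $\beta(Q)\neq 0$, then \eqref{eq:support} shows that all $t_i(Q)$ and $\varphi_i(Q)^{-1}$ lie in $E[[s]]$. So the coordinate ring of $C$ is contained in the local ring of $q$, contrary to $q\notin C'$. Therefore $\beta(Q)=0$. As $\partial_q$ factors through the completion, we get $\partial_q\xi=0$. It follows that $\theta(\dv g)=0$.

\smallskip
\noindent\emph{Step 3: evaluation.} The point $P$ is $R$-bounded, so $v(\varphi_i(P))=v(\pi_i)$. Thus $P\in V(L)$, and the entries of $\beta(P)$ have independent valuations modulo $2$ in $\Gamma_L=\Gamma_F\times\Z^m$. By Lemma \ref{lem:symbols}, $\theta(P)\neq 0$. Let $P_0\in U(\C)$ be a smooth point. It lies in $V(L)$ because $\pi_i\notin\C$, and $\theta(P_0)=0$ because $x_1(P_0)$ is a square.

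We may assume that $\widetilde{X}\to X$ is an isomorphism over the smooth locus, so that $[P]-[P_0]$ lifts to $A_0(\widetilde{X}_L)$. The composition
\begin{equation*}
\CH_0(\widetilde{X}_L)\to \CH_0(X_L)\to \CH_0(V)\xrightarrow{\ \theta\ } k_{n+m}(L)
\end{equation*}
sends this class to a nonzero element of a group of exponent $2$, as required.
\end{proof}

\section{Pfaffian complete intersections}
\label{sec:pfaffians}

In this section we prove the first part of Theorem \ref{thm:main}, and then write down the matrices used for the second part.

\subsection{The rational range}
\label{sec:rational}

The product of the affine cones $\{\Pf=0\}\subset\bigwedge^2\C^{2d_i}$ is an integral cone of codimension $c$. A tuple $\vec{A}$ is a linear map from $\C^{D+c+1}$ to $\bigoplus_i \bigwedge^2\C^{2d_i}$, and $X(\vec{A})$ is the projectivized preimage of this cone. By Bertini's theorem, $X(\vec{A})$ is integral of dimension $D$ for all $\vec{A}$ in a dense open set defined over $\Q$, provided that $D\geq 1$.

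\begin{proposition}
\label{prop:rational}
If $D\geq 2\delta$ and $\vec{A}$ is general, then $X(\vec{A})$ is rational.
\end{proposition}

\begin{proof}
For $c=1$, this is \cite[\S 8.2]{BCV}. In general, fix hyperplanes $H_i\subset\P^{2d_i-1}$, let $H=H_1\times\cdots\times H_c$, and consider
\begin{equation*}
I=\{(\lambda,a_1,\ldots,a_c)\in \P^{D+c}\times H \,:\, A_i(\lambda)a_i=0 \text{ for all } i\}.
\end{equation*}
The covector $A_i(\lambda)a_i$ annihilates $a_i$, and every covector with this property occurs for some $A_i$. So $I$ is the zero scheme of a general member of a space of sections that generates a vector bundle of rank $\sum_i(2d_i-1)=2\delta+c$. As $\dim H=2\delta$, the scheme $I$ is smooth of pure dimension $D$.

Each fiber of $I\to H$ is cut out of $\P^{D+c}$ by $2\delta+c$ linear equations, so it is a nonempty linear space. Hence $I$ is connected, therefore integral, and its generic fiber over $H$ is a projective space. Thus $I$ is rational. Finally, a singular skew-symmetric matrix of even size has corank at least $2$. So $I\to X(\vec{A})$ is surjective, and its fibers are products of linear spaces. Both varieties have dimension $D$, so this map is birational.
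\end{proof}

\subsection{A Pfaffian identity}

We identify skew-symmetric matrices with $2$-vectors. Let $J$ be a set of $d-1$ nonnegative integers, and consider the vector space with basis $\se,\sff$ and $\se_j,\sff_j$ for $j\in J$. The Pfaffian of $\omega$ is the coefficient of $\se\wedge\sff\wedge\bigwedge_{j}(\se_j\wedge\sff_j)$ in $\omega^d/d!$.

Let $\eps\in\C^{\times}$, and let $\ell$ and $x_j,y_j,g_j,h_j,u_j$ for $j\in J$ be linear forms, with $x_j\neq0$. Assume that $u_1=0$ if $1\in J$, and that all $u_j$ vanish if $1\notin J$. Define
\begin{equation}
\label{eq:omega}
\omega=\ell\,\se\wedge\sff+\sum_{j\in J}\big(x_j\,\se_j\wedge\sff_j+\se_j\wedge b_j-\sff_j\wedge b'_j\big),
\end{equation}
where
\begin{align*}
b_1&=\eps y_1\se-g_1\sff, & b'_1&=h_1\se+\eps^{-1}y_1\sff,\\
b_j&=y_j\se-g_j\sff-u_j\sff_1, & b'_j&=h_j\se+y_j\sff \qquad (j\neq 1).
\end{align*}
This is a skew-symmetric $(2d\times 2d)$--matrix of linear forms.

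\begin{lemma}
\label{lem:pfaffian}
We have
\begin{equation*}
\frac{\Pf(\omega)}{\prod_{j\in J}x_j}=\ell+\sum_{j\in J}\frac{y_j^2+g_jh_j}{x_j}+\sum_{j\in J\setminus\{1\}}\frac{u_j\,(g_1h_j+\eps y_1y_j)}{x_1x_j},
\end{equation*}
where the last sum is omitted if $1\notin J$.
\end{lemma}

\begin{proof}
We work over the field of rational functions. For any vectors $b,b'$,
\begin{equation*}
x_j\,\se_j\wedge\sff_j+\se_j\wedge b-\sff_j\wedge b'
= x_j\Big(\se_j+\frac{b'}{x_j}\Big)\wedge\Big(\sff_j+\frac{b}{x_j}\Big)+\frac{b\wedge b'}{x_j}.
\end{equation*}
Suppose that $\se_j$ and $\sff_j$ occur neither in $b,b'$ nor in the rest of the $2$-vector. After a unipotent change of basis, we may then delete $\se_j$ and $\sff_j$, replace the left side by $b\wedge b'/x_j$, and multiply the Pfaffian by $x_j$. We do this first for each $j\neq 1$, using
\begin{equation*}
b_j\wedge b'_j=(y_j^2+g_jh_j)\,\se\wedge\sff-u_j\,\sff_1\wedge b'_j.
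\end{equation*}
If $1\notin J$, we are done. Otherwise, the terms containing $u_j$ change $b'_1$ into $b'_1+\sum_{j\neq1}u_jb'_j/x_j$. We now eliminate $\se_1$ and $\sff_1$, and the formula follows from
\begin{equation*}
b_1\wedge b'_1=(y_1^2+g_1h_1)\,\se\wedge\sff, \qquad b_1\wedge b'_j=(\eps y_1y_j+g_1h_j)\,\se\wedge\sff \quad (j\neq 1). \qedhere
\end{equation*}
\end{proof}

\subsection{The model matrices}
\label{sec:model}

From now on, assume that $d_1\geq 4$, that $2\leq D<2\delta$, and that $(c,d_1,D)\neq(1,4,5)$. Then $\delta\geq3$, and $\delta\geq 4$ if $D\geq 5$. Set
\begin{equation*}
n=\begin{cases} 2 & \text{if } D\leq 4,\\ \max(3,\lfloor D/2\rfloor) & \text{if } D\geq 5.\end{cases}
\end{equation*}
We have $n\leq \delta-1$ and $0\leq D-n\leq n+1$. As homogeneous coordinates on $\P^{D+c}$ we take
\begin{equation*}
x_0,\ldots,x_n,\qquad y_0,\qquad z_2,\ldots,z_c,
\end{equation*}
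together with the first $D-n$ members of the list $y_1,\ldots,y_n,w$. The remaining members of this list are set equal to $0$. In particular, $w=0$ when $n=2$.

For $j\leq n$, the linear forms $g_j,h_j,u_j$ are given in Table \ref{tab:forms}. For $n<j<\delta$, set $x_j=x_0$ and $y_j=g_j=h_j=u_j=0$.

\begin{table}[h]
\centering
\begin{tabular}{|c||c|c|c||c|c|c|}
\hline
 & \multicolumn{3}{c||}{$n\geq 3$} & \multicolumn{3}{c|}{$n=2$}\\
\hline
$j$ & $g_j$ & $h_j$ & $u_j$ & $g_j$ & $h_j$ & $u_j$\\
\hline\hline
$0$ & $0$ & $w$ & $w$ & $px_1$ & $x_2$ & $0$\\
\hline
$1$ & $x_3$ & $px_2$ & $0$ & $x_0$ & $px_2$ & $0$\\
\hline
$2$ & $p(x_1+x_3+\cdots+x_n)$ & $x_0$ & $px_0$ & $px_1$ & $x_0$ & $px_0$\\
\hline
$3,\ldots,n$ & $px_2$ & $x_0$ & $0$ & & & \\
\hline
\end{tabular}
\medskip
\caption{The linear forms in the model matrices}
\label{tab:forms}
\end{table}

Partition $\{0,\ldots,\delta-1\}$ into sets $J_1,\ldots,J_c$ with $|J_i|=d_i-1$ and $0,1,2\in J_1$. Let
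\begin{equation*}
\ell_1=-x_0+z_2+\cdots+z_c,\qquad \ell_i=-z_i \quad (i\geq 2),\qquad \eps=p^{10d_1}.
\end{equation*}
The \emph{model matrix} $A_i^{\circ}$ is the matrix \eqref{eq:omega} for $J=J_i$ and $\ell=\ell_i$. Its coefficients are rational numbers of valuation at least $-10d_1$.

We pass to the affine chart $x_0=1$. By Lemma \ref{lem:pfaffian},
\begin{equation}
\label{eq:model}
\frac{\Pf(A_i^{\circ})}{\prod_{j\in J_i}x_j}=\ell_i+\Phi_i+\eps\,\Psi_i,
\end{equation}
where
\begin{equation*}
\Phi_i=\sum_{j\in J_i}\Big(\frac{y_j^2+g_jh_j}{x_j}+\frac{u_jg_1h_j}{x_1x_j}\Big)
\qquad\text{and}\qquad
\Psi_i=\sum_{j\in J_i}\frac{u_jy_1y_j}{x_1x_j}
\end{equation*}
have integer coefficients. Table \ref{tab:forms} gives
\begin{equation}
\label{eq:sum}
\sum_{i=1}^c(\ell_i+\Phi_i)=y_0^2-1+S,\qquad S=\sum_{j=1}^n\frac{y_j^2}{x_j}+\frac{x_3w^2}{x_1}+p\,G(x),
\end{equation}
where the term containing $w$ is absent if $n=2$, and
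\begin{equation}
\label{eq:G}
G=\begin{cases}
\dfrac{x_2x_3}{x_1}+\dfrac{x_3}{x_1x_2}+\dfrac{x_1}{x_2}+\displaystyle\sum_{j=3}^n\Big(\frac{x_j}{x_2}+\frac{x_2}{x_j}\Big) & \text{if } n\geq 3,\\[14pt]
x_1x_2+\dfrac{x_2}{x_1}+\dfrac{x_1}{x_2}+\dfrac{1}{x_1x_2} & \text{if } n=2.
\end{cases}
\end{equation}
For $i\geq 2$, the Laurent polynomial $\Phi_i$ is a sum of some of the terms of $S$.

\begin{example}
Consider quintic sevenfolds, so that $c=1$, $\delta=4$, $D=7$, and $n=3$. Up to terms divisible by $\eps$, the model is the hypersurface
\begin{equation*}
y_0^2+\frac{y_1^2}{x_1}+\frac{y_2^2}{x_2}+\frac{y_3^2}{x_3}+\frac{x_3w^2}{x_1}
+p\Big(\frac{x_2x_3}{x_1}+\frac{x_3}{x_1x_2}+\frac{x_1+x_3}{x_2}+\frac{x_2}{x_3}\Big)=1.
\end{equation*}
Its eight variables are carried by four pairs of rows of a $(10\times10)$--matrix. With one more variable, the general Pfaffian quintic is rational by Proposition \ref{prop:rational}.
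\end{example}

\section{Initial forms at independent points}
\label{sec:initial}

We now verify the hypotheses of Theorem \ref{thm:criterion}, with $R=4$, for all tuples close to the model. We keep the assumptions and notation of \S\ref{sec:model}.

\subsection{Tuples close to the model}

Call a tuple $\vec{A}$ over $\C$ \emph{close to the model} if $X(\vec{A})$ is integral of dimension $D$ and all coefficients of the matrices $A_i-A_i^{\circ}$ have valuation at least $10d_1^2$. Fix such a tuple, and let
\begin{equation*}
U=X(\vec{A})\cap\{x_0x_1\cdots x_n\neq0\}.
\end{equation*}
Let $t_1,\ldots,t_m$ be the list consisting of the affine coordinates on the chart $x_0=1$ and the functions $x_1^{-1},\ldots,x_n^{-1}$. These define a closed embedding of $U$.

The coefficients of $\Pf(A_i)-\Pf(A_i^{\circ})$ have valuation at least $10d_1^2-10d_1(d_i-1)\geq 10d_1$. By \eqref{eq:model}, the equations of $U$ therefore take the form
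\begin{equation}
\label{eq:perturbed}
\ell_i+\Phi_i+\Delta_i=0\qquad (i=1,\ldots,c),
\end{equation}
where $\Delta_i$ is a polynomial of degree at most $2d_1-1$ in $t_1,\ldots,t_m$ whose coefficients have valuation at least $10d_1$. In particular, $v(\Delta_i)\geq 5$ at every $5$-bounded point.

\begin{proposition}
\label{prop:gap}
Over any valued extension $F$, each independent $5$-bounded point of $U$ is $4$-bounded.
\end{proposition}

\begin{proof}
We use the same letters for the functions on $U$ and for their values at the given point. Set $\xi_j=v(x_j)$ for $j=1,\ldots,n$. These are independent modulo $2\Gamma_F$. As $\Gamma_F$ is torsion-free, they are also linearly independent over $\Z$.

We first show that the nonzero terms of $S$ have pairwise distinct valuations, none of them even. Modulo $2\Gamma_F$, the nonzero terms among $y_j^2/x_j$ and $x_3w^2/x_1$ have valuations $\xi_j$ and $\xi_1+\xi_3$, respectively. These classes are distinct and nonzero. Recall that $v(p)$ is even. By \eqref{eq:G}, the class of each term of $pG$ is the sum of $\xi_2$ and a nonempty set of other $\xi_j$. So it is nonzero, and it differs from all the previous classes. Finally, two terms of $pG$ have different exponents, and hence different valuations.

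It follows that $v(S)$ is the least valuation of a term of $S$, and that $v(S)$ is not even. Adding the equations \eqref{eq:perturbed} and using \eqref{eq:sum}, we get
\begin{equation*}
y_0^2=1-S-\sum_{i=1}^c\Delta_i,
\end{equation*}
where each $\Delta_i$ has positive valuation. If $v(S)<0$, then $v(S)=2v(y_0)$ is even, which is impossible. Also $v(S)\neq0$, as $0$ is even. Hence every term of $S$ has positive valuation, and $v(y_0)=0$.

In particular, each monomial of $G$ has valuation greater than $-1$. We deduce that
\begin{equation}
\label{eq:box}
|\xi_j|<4\qquad (j=1,\ldots,n).
\end{equation}
For $n=2$, this follows from $|\xi_1+\xi_2|<1$ and $|\xi_1-\xi_2|<1$. For $n\geq3$, the inequalities read
\begin{equation*}
\xi_2+\xi_3-\xi_1>-1,\qquad \xi_3-\xi_1-\xi_2>-1,\qquad \xi_1-\xi_2>-1,\qquad |\xi_j-\xi_2|<1\quad(j\geq3).
\end{equation*}
The second and fourth give $\xi_1<2$, and then the third gives $\xi_2<3$. The sum of the first and third gives $\xi_3>-2$, and then the fourth gives $\xi_2>-3$. Now the third gives $\xi_1>-4$, and the fourth gives $|\xi_j|<4$ for $j\geq3$. This proves \eqref{eq:box}.

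It remains to bound the other coordinates. As the terms of $S$ have positive valuation, we have $2v(y_j)>\xi_j>-4$ for $j\geq 1$, and $2v(w)>\xi_1-\xi_3>-8$ when $w$ is present. For $i\geq2$, Equation \eqref{eq:perturbed} says that $z_i=\Phi_i+\Delta_i$. Since $\Phi_i$ is a sum of terms of $S$, we get $v(z_i)>0$.
\end{proof}

In tropical terms, the proof shows that $y_0^2-1$ is the only initial form of \eqref{eq:sum} that occurs at these points. The region where it occurs has bounded image in the $\xi$-coordinates, because the origin is interior to the Newton polytope of $G$. We next lift a zero of this initial form.

\begin{proposition}
\label{prop:point}
Over some valued extension, the smooth locus of $U$ has an independent $4$-bounded point.
\end{proposition}

\begin{proof}
Adjoin $x_1,\ldots,x_n$ to $\C$ with infinitesimal valuations, and let $F$ be the strict henselization of this field. Set $y_1=\cdots=y_n=w=0$, and regard \eqref{eq:perturbed} as a system of $c$ polynomial equations over $F$ in the $c$ unknowns $y_0,z_2,\ldots,z_c$. The product of a Laurent monomial in the $x_j$ with a complex number of positive valuation has positive valuation. So the system has coefficients in the valuation ring of $F$, and its reduction is
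\begin{equation*}
y_0^2-1+z_2+\cdots+z_c=0,\qquad -z_2=\cdots=-z_c=0.
\end{equation*}
At the solution $(1,0,\ldots,0)$, the Jacobian determinant is $\pm2$, which is nonzero since $p$ is odd. By Hensel's lemma, this solution lifts to the valuation ring of $F$, and the Jacobian determinant at the lift is a unit. We obtain a smooth point of $U$. It is $4$-bounded, and it is independent because $v(x_1),\ldots,v(x_n)$ form a basis of the second factor of $\Gamma_F=\Gamma_{\C}\times\Z^n$.
\end{proof}

\subsection{Proofs of the main theorems}

Propositions \ref{prop:gap} and \ref{prop:point} and Theorem \ref{thm:criterion} combine to give the following.

\begin{theorem}
\label{thm:close}
If $\vec{A}$ is close to the model, then $X(\vec{A})$ satisfies all the conclusions of Theorem \ref{thm:main}(2). \qed
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) is Proposition \ref{prop:rational}. For part (2), choose one complex number for each coefficient of a tuple, so that these numbers are algebraically independent over $\Q$. After replacing some of them by their inverses, we may assume that all have nonnegative valuation. Let $\vec{B}$ be the tuple with these coefficients, and set
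\begin{equation*}
\vec{A}=\vec{A}^{\circ}+p^{10d_1^2}\vec{B}.
\end{equation*}
The coefficients of $\vec{A}$ are algebraically independent over $\Q$, so $X(\vec{A})$ is integral of dimension $D$ by \S\ref{sec:rational}. Thus $\vec{A}$ is close to the model, and Theorem \ref{thm:close} applies.

Any other tuple with algebraically independent coefficients is the image of $\vec{A}$ under an automorphism of the field $\C$, and the conclusions are invariant under such automorphisms. The remaining tuples lie in a countable union of hypersurfaces of the parameter space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hypersurface}]
In dimension at least $2$, this is the case $c=1$ of Theorem \ref{thm:main}. The singular locus of $\{\Pf=0\}\subset \bigwedge^2\C^{2d}$ has codimension $6$ in the ambient space. So a general Pfaffian plane curve of degree $d\geq5$ is smooth of positive genus, and hence is not stably rational.
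\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arithmetic}]
The tuples $\vec{A}^{\circ}+p^{10d_1^2}\vec{B}$, where $\vec{B}$ has integer coefficients, are defined over $\Q$ and are Zariski dense. Those lying in the dense open set from \S\ref{sec:rational} are close to the model, so Theorem \ref{thm:close} applies to them.
\end{proof}

\begin{remark}
\label{rmk:fivefold}
For a quartic hypersurface we have $\delta=3$, which forces $n\leq 2$ in our construction. The valuations of $x_1$ and $x_2$ span only three nonzero classes modulo $2$. Two are occupied by $y_1^2/x_1$ and $y_2^2/x_2$, and the third by the monomials of $G$. No class is left for the variable $w$, which is the reason that Theorem \ref{thm:main} makes no claim about Pfaffian quartic fivefolds.
\end{remark}

\end{document}
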